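\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\KB}{\mathsf{KB}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cost}{\operatorname{cost}}

\title{Cost as a radius of comparison for Boolean inverse monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Gaboriau's cost controls how far invariant means can be from determining the order on the Grothendieck group of the type monoid of a principal Boolean inverse monoid.
For a compactly generated, minimal, uniquely ergodic, treeable \'etale equivalence relation on the Cantor set, the largest radius of comparison of a minimal extension is exactly the cost minus one.
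For the free group of rank $k$ and the surface group of genus $g$, the largest radius of a free minimal Cantor action is the first $\ell^2$-Betti number, $k-1$ or $2g-2$.
Every group measure equivalent to a free product of two infinite groups has a free minimal Cantor action without dynamical comparison.
\end{abstract}
\maketitle

\section{Introduction}

This paper is devoted to the theorem below and to its consequences for group actions.
It is stated for \'etale equivalence relations, the Stone duals of principal Boolean inverse monoids.
The radius $\rho$ is the amount by which one type must exceed another, under every invariant measure, before it is certain to be the larger of the two in the Grothendieck group.
The number $s$ measures how far a measured relation splits as a free product, and $\kappa$ is a topological version of cost.
Precise definitions follow shortly.

\begin{theorem}[Radius and cost]\label{them:main}
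Let $R$ be a minimal Cantor relation.
\begin{enumerate}
\item There is a minimal extension $\widehat R$ of $R$ such that $\rho(\widehat R)\geq s(R,\mu)$ for every invariant probability measure $\mu$ of $R$.
\item Every extension $R'$ of $R$ satisfies $\rho(R')\leq \kappa(R)-1$.
\item If $R$ is compactly generated, has a unique invariant probability measure $\mu$, and is treeable with respect to $\mu$, then the largest radius of a minimal extension of $R$ is $\cost(R,\mu)-1$.
\end{enumerate}
\end{theorem}

A positive radius rules out dynamical comparison in the sense of Kerr \cite{Kerr}.
We obtain the following.

\begin{theorem}\label{them:groups}\mbox{}
\begin{enumerate}
\item A countable group that is measure equivalent to a free product of two infinite groups has a free minimal action on the Cantor set which preserves a probability measure and does not have dynamical comparison.
\item Let $G$ be a free group of finite rank $k\geq1$ or the fundamental group of a closed orientable surface of genus $g\geq 2$. Let $\beta$ be its first $\ell^2$-Betti number, that is, $k-1$ or $2g-2$.
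Every free minimal Cantor action of $G$ with an invariant probability measure has radius at most $\beta$, and is a factor of such an action with radius exactly $\beta$.
\end{enumerate}
\end{theorem}

The Booleanization \cite{Law} turns an inverse semigroup into a Boolean one by enlarging its supply of idempotents.
We ask what a further enlargement, one that keeps the monoid simple, can do to the type monoid.
Wehrung \cite{Weh} showed that every countable conical refinement monoid is a type monoid, so any restriction must come from the groupoid.
Amenability is one such restriction: comparison holds for amenable groups acting on the Cantor set \cite{GL} and for minimal amenable ample groupoids \cite{ET,LMW}.
In the other direction, Ara and Exel \cite{AE} gave non-minimal actions without comparison, and Boldrini and Prasad \cite{BP} gave minimal, topologically free actions of $F_\infty$ without it.
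Their actions are built to realize a prescribed monoid, whereas here the relation is prescribed.
We know of no earlier free minimal example for a one-ended group, such as a surface group, and of no earlier result identifying a radius of comparison with a cost.
Radii of comparison originate with Toms \cite{Toms}; a dynamical version for Cuntz comparison is studied in \cite{AP}.

Our lower bound uses a finite form of Marks's determinacy method \cite{Marks}; see \cite{BCGGRV} for such finite games.
We play the games on the Bass--Serre trees of a merely measurable free decomposition, in the spirit of \cite{AG}, and add up their values by mass transport.
This allows us to reach groups that do not split over a finite subgroup.
Minimality is obtained by planting patterns, as in \cite{Weiss,Elek}.
The rounding of real flows to integer flows is familiar from \cite{MU}.

For Boolean inverse monoids and their duality theory see \cite{Law2,Weh}, for invariant means see \cite{KLLR}, and for cost see \cite{Gab,KM}.
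We use the following dictionary and work throughout on its right-hand side.

\begin{center}\small
\begin{tabular}{|c||c|}\hline
{\bf Boolean inverse monoid} & {\bf Equivalence relation}\\ \hline\hline
Principal $0$-simplifying Tarski monoid & Minimal \'etale relation on the Cantor set\\ \hline
Normalized invariant mean & Invariant probability measure\\ \hline
Grothendieck group of the type monoid & Integer functions modulo boundaries\\ \hline
Adjoining idempotents & Passing to an extension\\ \hline
\end{tabular}
\end{center}

A {\em Cantor relation} is an equivalence relation $R$ on a Cantor set $Y$, equipped with a topology that makes it a second countable, locally compact, Hausdorff \'etale groupoid.
As part of the definition, we require the set $\M(R)$ of invariant Borel probability measures to be non-empty.
The compact-open partial bisections of $R$ form a countable Boolean inverse monoid $\KB(R)$, whose elements we regard as partial homeomorphisms of $Y$.
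We call $R$ {\em minimal} if every class is dense, and {\em compactly generated} if it is generated by a compact-open subset.
The elements $a=(a^-,a^+)$ of $R$ are called {\em arrows}.

An {\em extension} of $R$ is a Cantor relation $R'$ on a space $X$ together with a continuous surjection $\pi\colon X\to Y$ that maps each class bijectively onto a class and identifies $R'$ topologically with $\{(x,a)\in X\times R\colon \pi(x)=a^-\}$.
If $R$ is the orbit relation of a free action of a group $G$, then $R'$ is the orbit relation of a free action of $G$ for which $\pi$ is equivariant.

For $\mu\in\M(R)$ and a Borel set $E\subseteq R$, put
$$\nu_\mu(E)=\int |\{a\in E\colon a^-=y\}|\,d\mu(y).$$
We write $\nu$ when $\mu$ is understood.
The {\em mass transport principle} says that
$$\int\sum_b F(a,b)\,d\nu(a)=\int\sum_a F(a,b)\,d\nu(b)$$
for each non-negative or absolutely integrable Borel function $F$ on pairs of arrows lying in the same class.
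Points are included as identity arrows.
In particular, a Borel bijection between sets of arrows that keeps each arrow in its class preserves $\nu$.

A {\em flow} is a locally constant, compactly supported function $\psi\colon R\to\mathbb R$.
Its {\em boundary} is
$$\partial\psi(y)=\sum_{a^+=y}\psi(a)-\sum_{a^-=y}\psi(a).$$
Boundaries have integral zero for every invariant measure.
The quotient of $C(Y,\Z)$ by the boundaries of integer flows is the homology group $H_0(R)$, which is the Grothendieck group of the type monoid of $\KB(R)$.
We say that $q\in C(Y,\Z)$ is {\em positive in homology} if $q+\partial\psi\geq0$ for some integer flow $\psi$.

\medskip\noindent
{\bf Definition.}
The {\em radius} $\rho(R)\in[0,\infty]$ is the infimum of the numbers $r\geq0$ with the following property: every $q\in C(Y,\Z)$ such that $\int q\,d\mu>r$ for all $\mu\in\M(R)$ is positive in homology.
\medskip

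\begin{lemma}\label{lem:small}
Let $R$ be a minimal Cantor relation on $Y$ and let $\varepsilon>0$.
\begin{enumerate}
\item Each point has a clopen neighbourhood $V$ with $\mu(V)<\varepsilon$ for all $\mu\in\M(R)$.
\item For each $r\geq0$ there is $u\in C(Y,\N)$ with $r\leq\int u\,d\mu\leq r+\varepsilon$ for all $\mu\in\M(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Classes are infinite. So, given $N$, a small enough neighbourhood has $N$ pairwise disjoint images under elements of $\KB(R)$.

(2) Take $V$ as in (1).
By minimality and compactness, $Y$ has a finite clopen partition each of whose pieces is mapped into $V$ by an element of $\KB(R)$.
Let $n(y)$ be the number of preimages of $y$ under the resulting map $Y\to V$.
Then $n$ is continuous, vanishes off $V$, and has integral $1$ for every $\mu\in\M(R)$.
Put $u=\lceil rn\rceil$.
\end{proof}

A minimal Cantor relation has {\em comparison} if, whenever $A$ and $B$ are clopen and $\mu(A)<\mu(B)$ for all $\mu\in\M(R)$, some element of $\KB(R)$ maps $A$ into $B$.
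For group actions this is dynamical comparison.
It is equivalent to almost unperforation of the type monoid \cite{ABBL}.

\begin{lemma}\label{lem:comparison}
A minimal Cantor relation with comparison has radius zero.
\end{lemma}
\begin{proof}
Suppose that $\int q\,d\mu>0$ for all $\mu\in\M(R)$.
Since $\M(R)$ is compact, these integrals are at least some $\delta>0$.
Write $q=b-a$ with $a,b\in C(Y,\N)$ and put $C=\max b$.
By Lemma~\ref{lem:small}, we may write $a=\sum_{i=1}^n 1_{A_i}$, where the $A_i$ are clopen and $\mu(A_i)<\delta/C$ for all $\mu$.

Put $b_0=b$.
Suppose that $0\leq b_{i-1}\leq C$ and that $b_{i-1}$ is homologous to $b-\sum_{j<i}1_{A_j}$.
Then $\int b_{i-1}\,d\mu\geq\delta$, so the support of $b_{i-1}$ has measure at least $\delta/C$ for every $\mu$.
Comparison moves $A_i$ onto a subset $A_i'$ of this support, and we put $b_i=b_{i-1}-1_{A_i'}$.
The function $b_n$ is non-negative and homologous to $q$.
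\end{proof}

The next definition makes sense for any countable Borel equivalence relation with an invariant probability measure.

\medskip\noindent
{\bf Definition.}
A {\em splitting} of $(R,\mu)$ consists of a Borel equivalence relation $R_0\subseteq R$ on $Y$ and a Borel set $\Theta\subseteq R$ such that the following graph is a tree for almost every $R$-class $c$.
Its vertices are the $R_0$-classes in $c$, and each arrow $\theta\in\Theta$ in $c$ is an edge from $[\theta^-]_0$ to $[\theta^+]_0$.
Here $[y]_0$ is the $R_0$-class of $y$.
The {\em excess} of the splitting is
$$\nu(\Theta)-\int\frac{d\mu(y)}{|[y]_0|},$$
where $1/\infty=0$.
We write $s(R,\mu)$ for the supremum of the excesses of all splittings.
\medskip

The {\em cost} of $(R,\mu)$ is the infimum of $\nu(\Psi)$ over the Borel sets $\Psi$ that generate $R$ almost everywhere.
A {\em treeing} is a splitting in which $R_0$ is equality, and $(R,\mu)$ is {\em treeable} if it has one.
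By Gaboriau's theorem \cite{Gab}, a treeing satisfies $\nu(\Theta)=\cost(R,\mu)$.
Hence
\begin{equation}\label{eq:treeable}
s(R,\mu)\geq\cost(R,\mu)-1\quad\text{whenever $(R,\mu)$ is treeable.}
\end{equation}
Finally, put
$$\kappa(R)=\inf_\Phi\ \sup_{\mu\in\M(R)}\nu_\mu(\Phi),$$
where $\Phi$ ranges over the compact-open sets generating $R$. If there are none then $\kappa(R)=\infty$.

\begin{lemma}\label{lem:slide}
If $r<s(R,\mu)$, then there are a splitting $(R_0,\Theta)$ and a Borel set $Z\subseteq Y$ containing the endpoints of all arrows of $\Theta$ such that $\nu(\Theta)-\mu(Z)>r$.
\end{lemma}
\begin{proof}
Start with a splitting whose excess is greater than $r$.
Choose a Borel set $Z$ that meets every $R_0$-class and meets each finite one exactly once.
By the marker lemma \cite[Lemma~6.7]{KM}, the part of $Z$ lying in infinite classes can be given arbitrarily small measure.
So $\mu(Z)$ can be made arbitrarily close to $\int|[y]_0|^{-1}d\mu(y)$.
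Choose a Borel map $p\colon Y\to Z$ with $p(y)\in[y]_0$, and replace each $\theta\in\Theta$ by $(p(\theta^-),p(\theta^+))$.
This does not change the trees. It is almost everywhere injective, since trees have no multiple edges, and so it preserves $\nu(\Theta)$.
\end{proof}

\section{Proof of Theorem~\ref{them:main}}

We first construct $\widehat R$ by attaching almost arbitrary labels to the arrows of $R$.
We then read the labels as a real flow, and use a game to show that this flow cannot be rounded cheaply.
This gives part (1).
Parts (2) and (3) come from an explicit rounding procedure.
Throughout this section $R$ is a minimal Cantor relation on $Y$.

\subsection{Construction}

Choose compact-open sets $K_2\subseteq K_3\subseteq\cdots$ whose union is $R$, and let $I$ be their topological disjoint union.
An element $(m,a)$ of $I$, where $a\in K_m$, is a {\em slot in layer $m$}.
A {\em labelling} of a class $c$ is a function $x$ that assigns a value $x(m,a)\in\{0,\dots,m-1\}$ to each slot $(m,a)$ with $a$ in $c$.
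Let $\widetilde X$ be the set of pairs $(y,x)$ in which $y\in Y$ and $x$ is a labelling of the class of $y$. Put $\pi(y,x)=y$.

A {\em chart} is a map $\alpha\colon V\to I$ of the form $\alpha(y)=(m,(\gamma y,\gamma' y))$, where $\gamma,\gamma'\in\KB(R)$ have domain $V$.
It is a homeomorphism onto a compact-open subset of one layer, and that subset has $\nu_\mu$-measure $\mu(V)$.
There are countably many charts, and each slot in the class of $y$ is the value at $y$ of some chart.

We record a point $(y,x)$ by $y$ together with the values $x(\alpha(y))$ for all charts $\alpha$, using a blank symbol when $\alpha$ is not defined at $y$.
Any two charts agree on a clopen set.
It follows that this identifies $\widetilde X$ with a closed subset of the product of $Y$ and countably many finite sets.
We give $\widetilde X$ the resulting compact, metrizable, zero-dimensional topology.

Declare $(y,x)$ and $(z,x)$ to be equivalent whenever $y$ and $z$ are.
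For $\gamma\in\KB(R)$, the map $(y,x)\mapsto(\gamma y,x)$ is continuous, because a chart precomposed with $\gamma$ is a chart.
Thus $R$ acts continuously on $\widetilde X$.

\begin{proposition}\label{prop:construction}
There are an open set $D\subseteq I$ and a locally constant function $p\colon D\to\N$, taking values less than $m$ in layer $m$, with the following properties.
\begin{enumerate}
\item The set $D_m=\{a\colon (m,a)\in D\}$ satisfies $\nu_\mu(D_m)\leq 1/m$ for all $m$ and all $\mu\in\M(R)$.
\item Let $X$ consist of those $(y,x)\in\widetilde X$ for which $x$ agrees with $p$ on every slot of $D$ in the class of $y$. Then the relation $\widehat R$ induced on $X$ is a minimal extension of $R$.
\end{enumerate}
\end{proposition}
\begin{proof}
List the clopen subsets of $\widetilde X$ as $W_1,W_2,\dots$.
We construct compact-open sets $\varnothing=D^0\subseteq D^1\subseteq\cdots$ and locally constant functions $p^n$ on $D^n$, each extending the one before.
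Let $X^n$ be the closed invariant set of points whose labellings agree with $p^n$.

If $W_n$ misses $X^{n-1}$, we change nothing at stage $n$.
Otherwise, choose $(y_0,x_0)\in W_n\cap X^{n-1}$.
There are a clopen neighbourhood $V$ of $y_0$ and charts $\alpha_1,\dots,\alpha_k$ on $V$, with $k\geq1$ and with distinct values at $y_0$, such that
$$y\in V\text{ and }x(\alpha_i(y))=x_0(\alpha_i(y_0))\text{ for all }i\quad\Longrightarrow\quad(y,x)\in W_n.$$
Let $\ell$ be the highest layer that these charts use.
By shrinking $V$, and using Lemma~\ref{lem:small}, we may arrange the following.
\begin{itemize}
\item The sets $\alpha_i(V)$ are pairwise disjoint.
\item Each $\alpha_i(V)$ either misses $D^{n-1}$, or lies in $D^{n-1}$ and $p^{n-1}$ is constant on it. In the second case the constant is $x_0(\alpha_i(y_0))$.
\item $k\mu(V)\leq 2^{-n}/\ell$ for all $\mu\in\M(R)$.
\end{itemize}
Put $D^n=D^{n-1}\cup\bigcup_i\alpha_i(V)$, and let $p^n$ take the value $x_0(\alpha_i(y_0))$ on $\alpha_i(V)$.
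Every point of $X^n$ above $V$ now belongs to $W_n$.
Since $R$ is minimal, every class in $X^n$ meets $W_n$.

Let $D$ and $p$ be the unions of the $D^n$ and the $p^n$, so that $X=\bigcap_nX^n$.
Stage $n$ adds slots to layer $m$ only when $m\leq\ell$, and then adds measure at most $2^{-n}/m$.
This proves (1).

Giving the label $0$ to all slots outside $D$ defines an equivariant Borel section $Y\to X$.
Thus $X$ maps onto $Y$, and every invariant measure lifts to $X$.
If a clopen set $W_n$ meets $X$, then it meets $X^{n-1}$, and so it meets every class in $X$.
Thus all classes are dense in $X$.
They are also infinite, so the compact space $X$ has no isolated points and is a Cantor set.
This proves (2).
\end{proof}

\subsection{A game on a tree}

The next lemma is purely combinatorial.
Think of $f_\theta(\omega)$ as the amount that some local rule sends along the edge $\theta$ when the input is $\omega$.
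For each vertex we find an input that makes all of its edges drain it at the same time.

\begin{lemma}\label{lem:game}
Let $T$ be a countable tree in which each edge $\theta$ is oriented from $\theta^-$ to $\theta^+$ and carries an integer $m_\theta\geq1$.
Let $\Omega$ be the set of functions $\omega$ on the edges with $\omega(\theta)\in\{0,\dots,m_\theta-1\}$.
For each edge $\theta$, let $f_\theta\colon\Omega\to\mathbb R$ depend only on the coordinates in a finite set $E_\theta$, and suppose that
$$f_\theta(\omega)+\omega(\theta)/m_\theta\in\Z\quad\text{for all }\omega\in\Omega.$$
Then there are elements $\omega_v\in\Omega$, one for each vertex $v$, such that for every edge $\theta$
$$f_\theta(\omega_{\theta^-})-f_\theta(\omega_{\theta^+})\geq1-1/m_\theta.$$
\end{lemma}
\begin{proof}
Fix a linear order on the edges, and order the assignments of values to any finite set of edges lexicographically.
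An edge has {\em depth $i$ from $v$} if its nearer endpoint is at distance $i-1$ from $v$.

Let $\theta$ have endpoints $v$ and $w$.
Put $F_{v,\theta}=f_\theta$ if $v=\theta^-$ and $F_{v,\theta}=-f_\theta$ if $v=\theta^+$.
Let $E_i(v,\theta)$ consist of the edges of $E_\theta\setminus\{\theta\}$ that lie on the same side of $\theta$ as $v$ and have depth $i$ from $v$.
Choose $N$ so that $E_i(v,\theta)$ and $E_i(w,\theta)$ are empty for $i>N$.
Let $\xi_i$ range over the assignments on $E_i(v,\theta)$ and $\eta_i$ over those on $E_i(w,\theta)$.
For $0\leq j<m_\theta$, define
\begin{equation}\label{eq:value}
g_{v,\theta}(j)=\min_{\xi_1}\max_{\eta_1}\cdots\min_{\xi_N}\max_{\eta_N}F_{v,\theta}(j,\xi_1,\eta_1,\dots,\xi_N,\eta_N),
\end{equation}
where $j$ is the value given to $\theta$ itself.
Put $G_{v,\theta}=\max_jg_{v,\theta}(j)$.

We have $F_{w,\theta}=-F_{v,\theta}$.
Applying the inequality $\max\min\leq\min\max$ to each consecutive pair of variables gives
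$$-g_{w,\theta}(j)=\max_{\eta_1}\min_{\xi_1}\cdots\max_{\eta_N}\min_{\xi_N}F_{v,\theta}\leq g_{v,\theta}(j).$$
The number $g_{v,\theta}(j)$ is a value of $F_{v,\theta}$ at an input with $\omega(\theta)=j$.
So, as $j$ varies, we obtain $m_\theta$ elements of $\frac1{m_\theta}\Z$ that are distinct modulo $\Z$.
Therefore
\begin{equation}\label{eq:gap}
G_{v,\theta}+G_{w,\theta}\geq\max_jg_{v,\theta}(j)-\min_jg_{v,\theta}(j)\geq1-1/m_\theta.
\end{equation}

We now fix $v$ and define $\omega_v$ by recursion on depth from $v$.
For each edge $\theta$ at $v$, let $\omega_v(\theta)$ be the least $j$ with $g_{v,\theta}(j)=G_{v,\theta}$.
Suppose that $\omega_v$ has been defined on all edges of depth at most $i$, and let $\theta$ join $v$ to $w$.
The variables $j,\xi_1,\eta_1,\dots,\eta_{i-1},\xi_i$ in \eqref{eq:value} concern edges of depth at most $i$, so $\omega_v$ already gives them values.
The edges of $E_i(w,\theta)$ have depth $i+1$.
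With the earlier variables fixed at their values, give these edges the least assignment $\eta_i$ that attains the maximum over $\eta_i$ in \eqref{eq:value}.
Different edges $\theta$ at $v$ lead to different branches of $T$, so these instructions do not conflict.
Give all remaining edges of depth $i+1$ the value $0$.

In this process each maximum in \eqref{eq:value} is attained, and each minimum is replaced by the value at a particular assignment.
Hence $F_{v,\theta}(\omega_v)\geq G_{v,\theta}$ for every edge $\theta$ at $v$.
Add the inequalities for the two endpoints of $\theta$ and apply \eqref{eq:gap}.
\end{proof}

\begin{remark}\label{rem:borel}
Once the linear order is fixed, the proof makes no further choices. Each value $\omega_v(\theta)$ is obtained by a recursion of finite length from minima and maxima over finite sets.
Suppose that the trees come from a splitting, and that the order, the integers $m_\theta$, the sets $E_\theta$ and the functions $f_\theta$ are given in a Borel way.
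Then $(y,\theta)\mapsto\omega_{[y]_0}(\theta)$ is Borel, by induction on depth.
\end{remark}

\subsection{The lower bound}

Here we prove part (1) of Theorem~\ref{them:main}.
Let $\mu\in\M(R)$ and $0\leq r<s(R,\mu)$.
It is enough to find $q\in C(X,\Z)$ that is not positive in homology and has integral at least $r$ for every measure in $\M(\widehat R)$.

\medskip\noindent
{\em Step 1: the function $q$.}
By Lemma~\ref{lem:slide}, there are a splitting $(R_0,\Theta)$, a Borel set $Z$ containing the endpoints of $\Theta$, and $\varepsilon>0$ such that $\nu(\Theta)-\mu(Z)>r+\varepsilon$.
Put $\Theta_m=(\Theta\cap K_m)\setminus D_m$.
Then $\nu(\Theta_m)$ is finite, and it tends to $\nu(\Theta)$ by Proposition~\ref{prop:construction}(1).
Fix $m$ so large that
\begin{equation}\label{eq:choice}
(1-1/m)\,\nu(\Theta_m)>r+\varepsilon+\mu(Z)+1/m.
\end{equation}
Take $u$ from Lemma~\ref{lem:small}(2), for these values of $r$ and $\varepsilon$.

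Let $\varphi$ be the flow on $\widehat R$ whose value on the arrow from $(y,x)$ to $(z,x)$ is $x(m,(y,z))/m$ if $(y,z)\in K_m$, and is $0$ otherwise.
Define
$$q=u\circ\pi+\lceil-\partial\varphi\rceil\in C(X,\Z).$$
Every invariant measure on $X$ gives $\partial\varphi$ integral zero and projects to an invariant measure on $Y$.
So it gives $q$ integral at least $r$.

Suppose, for a contradiction, that $q+\partial\psi\geq0$ for some integer flow $\psi$ on $\widehat R$.
There are a constant $C$ and a compact-open set $Q\subseteq R$ such that $|\psi|\leq C$ and the support of $\psi$ lies above $Q$.
Since $\psi$ is locally constant with compact support, there is also a finite set of charts with the following property.
The value of $\psi$ on the arrow from $(y,x)$ to $(z,x)$ is determined by $(y,z)$ and the labels $x(\alpha(y))$, where $\alpha$ runs over the charts in this set that are defined at $y$.

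\medskip\noindent
{\em Step 2: an inequality at each point.}
Discard an invariant null set, so that the splitting gives a tree in every class.
Put $m_\theta=m$ for $\theta\in\Theta_m$ and $m_\theta=1$ for the other $\theta\in\Theta$.
For a class $c$, let $\Omega_c$ be the set of inputs on its tree, as in Lemma~\ref{lem:game}.

Each $\omega\in\Omega_c$ determines a labelling $x_\omega$ of $c$.
It agrees with $p$ on $D$, takes the value $\omega(\theta)$ on the slot $(m,\theta)$ for $\theta\in\Theta_m$, and is zero elsewhere.
Thus $(y,x_\omega)\in X$ for all $y\in c$.
For an arrow $a$ in $c$, let $\psi_\omega(a)$ be the value of $\psi$ on the arrow from $(a^-,x_\omega)$ to $(a^+,x_\omega)$.
It is an integer, and it depends only on a finite set of coordinates of $\omega$ that is a Borel function of $a$.

On the class labelled by $x_\omega$, we have $\varphi=\varphi_\omega+\varphi'$.
Here $\varphi_\omega(\theta)=\omega(\theta)/m$ for $\theta\in\Theta_m$ and $\varphi_\omega$ vanishes elsewhere, while $\varphi'$ is supported on $D_m$ and takes values in $[0,1)$.
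Let $d(y)$ be the number of arrows $a\in D_m$ with $a^-=y$.
Then $\lceil-\partial\varphi'\rceil\leq d$.
Since $\partial\varphi_\omega$ vanishes off $Z$, we also have $\lceil-\partial\varphi_\omega\rceil\leq-\partial\varphi_\omega+1_Z$.
Put $h=u+1_Z+d$.
The inequality $q+\partial\psi\geq0$ gives
\begin{equation}\label{eq:point}
h(y)+\partial\psi_\omega(y)-\partial\varphi_\omega(y)\geq0\quad\text{for all }y\in c\text{ and all }\omega\in\Omega_c.
\end{equation}
By \eqref{eq:choice},
\begin{equation}\label{eq:h}
\int h\,d\mu\leq r+\varepsilon+\mu(Z)+1/m<(1-1/m)\,\nu(\Theta_m).
\end{equation}

\medskip\noindent
{\em Step 3: moving the flow onto the trees.}
For an arrow $a$ and an edge $\theta$ in the same class, consider the geodesic from $[a^-]_0$ to $[a^+]_0$ in the tree of that class.
Let $\sigma(a,\theta)$ be $1$ if the geodesic traverses $\theta$ forwards, $-1$ if it traverses $\theta$ backwards, and $0$ otherwise.
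Let $Q_L$ be the set of $a\in Q$ whose geodesic has length at most $L$.
As $L\to\infty$, we have $\nu(Q\setminus Q_L)\to0$.

Fix $L$.
By mass transport,
\begin{equation}\label{eq:finite}
\int_\Theta\sum_{a\in Q_L}|\sigma(a,\theta)|\,d\nu(\theta)\leq L\,\nu(Q)<\infty.
\end{equation}
After discarding another invariant null set, we may therefore assume that the sum
$$f_\theta(\omega)=\sum_{a\in Q_L}\sigma(a,\theta)\,\psi_\omega(a)-\varphi_\omega(\theta)$$
has finitely many terms with $\sigma(a,\theta)\neq0$, for every $\theta\in\Theta$.
Then $f_\theta$ depends on finitely many coordinates, and $f_\theta(\omega)+\omega(\theta)/m_\theta$ is an integer.

Apply Lemma~\ref{lem:game} in each class, using a fixed Borel linear order on $R$.
Write $\omega(y)$ for the input assigned to the vertex $[y]_0$. It depends on $y$ in a Borel way, by Remark~\ref{rem:borel}.
We obtain
\begin{equation}\label{eq:loss}
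f_\theta(\omega(\theta^+))-f_\theta(\omega(\theta^-))\leq-(1-1/m)\,1_{\Theta_m}(\theta)\quad\text{for all }\theta\in\Theta.
\end{equation}

\medskip\noindent
{\em Step 4: integration.}
At each point $y$, apply \eqref{eq:point} with the input $\omega(y)$, and integrate over $y$.
Each arrow contributes once at each of its endpoints, and so
\begin{align*}
0\leq\int h\,d\mu&+\int_Q\big(\psi_{\omega(a^+)}(a)-\psi_{\omega(a^-)}(a)\big)\,d\nu(a)\\
&-\int_{\Theta_m}\big(\varphi_{\omega(\theta^+)}(\theta)-\varphi_{\omega(\theta^-)}(\theta)\big)\,d\nu(\theta).
\end{align*}
The arrows in $Q\setminus Q_L$ contribute at most $2C\nu(Q\setminus Q_L)$.
For $a\in Q_L$, we use the fact that $\omega(y)$ depends only on $[y]_0$ and telescope along the geodesic of $a$:
$$\psi_{\omega(a^+)}(a)-\psi_{\omega(a^-)}(a)=\sum_{\theta\in\Theta}\sigma(a,\theta)\big(\psi_{\omega(\theta^+)}(a)-\psi_{\omega(\theta^-)}(a)\big).$$
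By \eqref{eq:finite}, mass transport allows us to integrate over $\theta$ instead of $a$.
Using the definition of $f_\theta$ and then \eqref{eq:loss}, we find that
\begin{align*}
0&\leq\int h\,d\mu+2C\nu(Q\setminus Q_L)+\int_\Theta\big(f_\theta(\omega(\theta^+))-f_\theta(\omega(\theta^-))\big)\,d\nu(\theta)\\
&\leq\int h\,d\mu+2C\nu(Q\setminus Q_L)-(1-1/m)\,\nu(\Theta_m).
\end{align*}
None of $h$, $C$, $Q$ and $m$ depends on $L$.
Letting $L\to\infty$ contradicts \eqref{eq:h}.
Thus $q$ is not positive in homology, and part (1) is proved. \qed

\subsection{The upper bound}

We begin with the standard criterion for the existence of a real flow.

\begin{lemma}\label{lem:hb}
Let $R'$ be a Cantor relation on $X'$, and let $f\in C(X',\mathbb R)$ have positive integral for every measure in $\M(R')$.
Then $f+\partial\varphi>0$ for some real flow $\varphi$.
\end{lemma}
\begin{proof}
Otherwise the affine subspace of all functions $f+\partial\varphi$ misses the open convex cone of strictly positive functions.
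The Hahn--Banach theorem gives a non-zero positive functional that vanishes on boundaries and is non-positive on $f$.
After normalization it is an invariant probability measure, a contradiction.
\end{proof}

\begin{proposition}\label{prop:upper}
Every extension $R'$ of $R$ satisfies $\rho(R')\leq\kappa(R)-1$.
\end{proposition}
\begin{proof}
Let $\Phi$ be a compact-open generating set, put $t=\sup_\mu\nu_\mu(\Phi)$, and let $\varepsilon>0$.
Choose a non-empty clopen set $V$ with $\mu(V)<\varepsilon$ for all $\mu\in\M(R)$.
By minimality and compactness, the distance to $V$ in the graph $\Phi$ is bounded and locally constant.
For each $y\notin V$, choose continuously an arrow $e_y\in\Phi$ that joins $y$, in either direction, to a point nearer to $V$.

The arrows $e_y$ are distinct, and they form a compact-open set $\Phi_0$ with $\nu_\mu(\Phi_0)=1-\mu(V)$.
The components of $\Phi_0$ are finite trees, each containing exactly one point of $V$, which we call its root.
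Put $\Phi_1=\Phi\setminus\Phi_0$, and let $h(y)$ be the number of $a\in\Phi_1$ with $a^+=y$.
Then $\int h\,d\mu\leq t-1+\varepsilon$ for all $\mu\in\M(R)$.
Lift all these objects to $R'$, keeping their names.

Let $q$ be a continuous integer-valued function whose integral exceeds $t-1+\varepsilon$ for every measure in $\M(R')$.
By Lemma~\ref{lem:hb}, there is a real flow $\varphi$ with $q-h+\partial\varphi\geq0$.
Each compact-open subset of $R'$ is a finite disjoint union of bisections that are sets of identities or products of bisections inside $\Phi$ and $\Phi^{-1}$.
So we may assume that $\varphi$ is supported on $\Phi$, without changing $\partial\varphi$.

Write $\varphi=\varphi_0+\psi+\varphi_1$.
Here $\varphi_0$ is the restriction of $\varphi$ to $\Phi_0$, and $\psi$ and $\varphi_1$ are the integer and fractional parts of its restriction to $\Phi_1$.
Since $0\leq\varphi_1<1$, we have $\partial\varphi_1\leq h$.
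Hence $q+\partial\psi+\partial\varphi_0\geq0$.
The function $\partial\varphi_0$ has sum zero on each of our finite trees, so the integer-valued function $q+\partial\psi$ has non-negative sum on each of them.
A further integer flow moves the value at every point to the root of its tree, and the resulting function is non-negative.
Thus $\rho(R')\leq t-1+\varepsilon$.
\end{proof}

\begin{lemma}\label{lem:cost}
If $R$ is compactly generated and $\M(R)=\{\mu\}$, then $\kappa(R)=\cost(R,\mu)$.
\end{lemma}
\begin{proof}
Only the inequality $\kappa(R)\leq\cost(R,\mu)$ needs proof.
Let $K$ be a compact-open generating set, let $\Psi$ be a Borel set generating $R$ almost everywhere, and let $\varepsilon>0$.
There are an integer $L$ and a compact-open set $K'$ with the following property: outside a subset of measure less than $\varepsilon$, every arrow of $K$ has its endpoints joined by a path of length at most $L$ in $\Psi\cap K'$.

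Choose a compact-open set $\Phi\subseteq K'$ whose symmetric difference with $\Psi\cap K'$ has measure less than $\eta$.
The graphs $K$ and $K'$ have bounded degree.
So the arrows of $K$ having such a path through this symmetric difference have measure at most $B\eta$, where $B$ does not depend on $\eta$.
Let $K''$ be the set of arrows of $K$ whose endpoints are not joined by a path of length at most $L$ in $\Phi$.
It is compact-open and has measure at most $\varepsilon+B\eta$.
The set $\Phi\cup K''$ generates $R$, and its measure is at most $\nu(\Psi)+\eta+\varepsilon+B\eta$.
Let $\eta$ and then $\varepsilon$ tend to zero.
\end{proof}

Part (2) of Theorem~\ref{them:main} is Proposition~\ref{prop:upper}.
Under the hypotheses of part (3), Proposition~\ref{prop:upper} and Lemma~\ref{lem:cost} bound the radius of every extension by $\cost(R,\mu)-1$.
By part (1) and \eqref{eq:treeable}, the minimal extension $\widehat R$ attains this bound.
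The proof of Theorem~\ref{them:main} is complete. \qed

\section{Applications and examples}

\subsection{Groups measure equivalent to free products}

We use the following theorem of Elek \cite[Theorem~2]{Elek}.
Every countably infinite group has a free minimal action on the Cantor set into which each of its free probability-measure-preserving Borel actions embeds, by an equivariant Borel map defined on an invariant conull set.

\begin{proposition}\label{prop:criterion}
Suppose that a countably infinite group $G$ has a free probability-measure-preserving action whose orbit relation has a splitting of positive excess.
Then $G$ has a free minimal Cantor action, with an invariant probability measure, that does not have comparison.
\end{proposition}
\begin{proof}
Use Elek's theorem to transfer the measure and the splitting to a free minimal Cantor action, with orbit relation $R$.
Then $s(R,\mu)>0$.
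The extension $\widehat R$ of Theorem~\ref{them:main}(1) is the orbit relation of a free minimal action of $G$, and it has positive radius.
Apply Lemma~\ref{lem:comparison}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{them:groups}(1)]
Let $G$ be measure equivalent to $G_1*G_2$, where $G_1$ and $G_2$ are infinite.
Measure equivalent groups have free ergodic actions that are stably orbit equivalent; see \cite{Fur}.
So there is an ergodic measure-preserving countable relation $S$ on a finite measure space $(U\sqcup U',\lambda)$ whose restrictions to $U$ and $U'$ are the orbit relations of free actions of $G$ and $G_1*G_2$.
Normalize so that $\lambda(U)=1$.

Let $S_i$ be the orbit relation of $G_i$ on $U'$.
In each orbit of $G_1*G_2$, consider the graph whose vertices are the $S_1$-classes and the $S_2$-classes, with each point $z$ as an edge joining its two classes.
This is the Bass--Serre tree of the free product.
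We copy these trees into $U$.

Let $0<2\delta<\min\{1,\lambda(U')\}$.
The classes of $S_i$ are infinite, so there are Borel sets $Z_i\subseteq U'$ of measure less than $\delta$ meeting every $S_i$-class.
Choose Borel maps $p_i\colon U'\to Z_i$ that preserve $S_i$-classes.
By ergodicity, after discarding a null set, there are Borel injections $\iota_i\colon Z_i\to U$ with disjoint images that preserve $S$-classes.
Let $Z$ be the union of the two images.

Define $R_0$ on $Z$ by carrying over the restriction of $S_i$ to $Z_i$ along $\iota_i$, for $i=1,2$.
Extend $R_0$ to $U$ by attaching each remaining point, in a Borel way, to the class of a point of $Z$ in its $G$-orbit.
Put
$$\Theta=\{(\iota_1p_1(z),\iota_2p_2(z))\colon z\in U'\}.$$
Distinct points $z$ give distinct arrows, because an $S_1$-class and an $S_2$-class share at most one point.
Hence $\nu(\Theta)=\lambda(U')$ by mass transport.
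The graphs defined by $(R_0,\Theta)$ are the Bass--Serre trees, so this pair is a splitting.
Every $R_0$-class meets $Z$, and therefore $\int_U|[y]_0|^{-1}d\lambda(y)\leq\lambda(Z)<2\delta$.
The excess is thus positive, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{example}
Every lattice in $\mathrm{PSL}_2(\mathbb R)$ is measure equivalent to $F_2=\Z*\Z$, so Theorem~\ref{them:groups}(1) applies to it.
The cocompact lattices are one-ended.
More generally, a treeable free action of a non-amenable group has cost greater than $1$ \cite{Gab}.
By \eqref{eq:treeable}, Proposition~\ref{prop:criterion} therefore covers all non-amenable treeable groups.
For each of these groups, the type monoid of the resulting Tarski monoid is simple and has a state, but is not almost unperforated.
\end{example}

\subsection{Free groups and surface groups}

For these groups we do not need unique ergodicity.

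\begin{proof}[Proof of Theorem~\ref{them:groups}(2)]
Let $R$ be the orbit relation of the given action on $Y$, and let $\mu\in\M(R)$.
By parts (1) and (2) of Theorem~\ref{them:main}, it is enough to prove that $s(R,\mu)\geq\beta$ and $\kappa(R)\leq\beta+1$.

If $G$ is free of rank $k$, the arrows $(y,\gamma y)$ with $\gamma$ in a basis form a compact-open treeing.
It has measure $k$ for every invariant measure, and both inequalities follow.

Let $G$ be the surface group of genus $g$.
Every free probability-measure-preserving action of $G$ is treeable \cite[Theorem~1]{CGMT} and has cost $2g-1$ \cite{Gab}.
So $s(R,\mu)\geq2g-2$ by \eqref{eq:treeable}.

To bound $\kappa(R)$, let $\Phi$ consist of the arrows given by the $2g$ standard generators.
In each orbit, $\Phi$ is the $1$-skeleton of a tiling of the hyperbolic plane by $4g$-gons, with one tile for each point of the orbit.
Call two points adjacent if their tiles share an edge.
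This defines a compact-open graph that is connected on each orbit.

Let $\varepsilon>0$, and choose a non-empty clopen set $V$ with $\mu'(V)<\varepsilon$ for all $\mu'\in\M(R)$.
The distance to $V$ in the adjacency graph is bounded and locally constant.
For each $y\notin V$, choose continuously an edge $e_y$ that the tile of $y$ shares with the tile of a point nearer to $V$.
These edges are distinct.
Deleting them from $\Phi$ leaves a compact-open set $\Phi'$ of measure at most $2g-1+\varepsilon$ for every invariant measure.

Each edge of the tile of $y$ other than $e_y$ either lies in $\Phi'$ or equals $e_z$ for a point $z$ farther from $V$ than $y$.
By downward induction on the distance to $V$, the endpoints of every $e_y$ are joined by a path in $\Phi'$.
Thus $\Phi'$ generates $R$, and $\kappa(R)\leq2g-1$.
\end{proof}

\begin{example}
Let $G$ be infinite, finitely generated and residually finite, and let $R$ be the orbit relation of its action on its profinite completion.
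This action is free, minimal and uniquely ergodic.
A continuous integer-valued function factors through a finite quotient of $G$, and so is homologous to a multiple of the indicator function of one coset.
Hence $\rho(R)=0$.

By Theorem~\ref{them:main}(2) and Lemma~\ref{lem:cost}, every extension has radius at most $\cost(R,\mu)-1$.
When the cost is $1$, no adjunction of idempotents can create a positive radius.
When $G$ is the surface group of genus $g$, the same starting point has a minimal extension of radius $2g-2$.
\end{example}

\begin{remark}
The results above have three limits.
First, we have not shown that the bound $\cost(R,\mu)-1$ in Theorem~\ref{them:main}(3) is attained without treeability.
Second, our upper bounds concern the Grothendieck group only. The lower bounds pass to the type monoid, since an inequality there implies one in the group, but the converse implication is not available.
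Third, the extensions that we construct are not uniquely ergodic, so they do not settle Bell's question \cite[Question~2]{Bell} about strictly ergodic actions.
\end{remark}

\end{document}
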